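\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\curv}{curv}
\DeclareMathOperator{\edim}{edim}
\newcommand{\m}{\mathfrak m}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\leqslant}
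\newcommand{\gs}{\geqslant}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Order of growth of homotopy groups and deviations]{The order of growth of rational homotopy groups and of deviations of local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The rational homotopy groups of a simply connected finite complex either vanish in high degrees or grow exponentially. We determine their order of growth in the second case. If the complex has dimension $N$, then the ranks of any $N-1$ consecutive homotopy groups near a large degree $n$ add up to $\gamma^n/n$, up to bounded factors, where $\gamma$ is the growth rate of the loop space homology. We also prove that the $n$th deviation of a local ring that is not a complete intersection has order $\gamma^n/n$, where $\gamma$ is the curvature of the residue field. No assumption is made on the Poincar\'e series or on the characteristic of the ring. The proof uses a maximal family of syzygies that are Tor-independent on average as a substitute for a system of parameters.
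\end{abstract}

\keywords{Rational homotopy groups, deviations, homotopy Lie algebra, Betti numbers, Tor-independence, Poincar\'e series.}
\subjclass[2020]{55P62, 13D02, 13D07, 13D40, 55Q52.}

\maketitle

\section{Introduction}

Let $X$ be a simply connected finite CW complex and let $(R,\m,k)$ be a commutative Noetherian local ring. This paper is about the following two sequences.
\begin{enumerate}
\item The ranks $\eps_n(X)=\rank\pi_{n+1}(X)$ of the homotopy groups of $X$.
\item The deviations $\eps_n(R)$ of $R$.
\end{enumerate}
Each one lists the dimensions of a graded Lie algebra, and each one is determined by a Poincar\'e series through the product
\begin{equation}\label{product}
\prod_{n\text{ odd}}(1+t^n)^{\eps_n}\Big/\prod_{n\text{ even}}(1-t^n)^{\eps_n}.
\end{equation}
In (1) this is the Poincar\'e series of $H_*(\Omega X;\QQ)$, and in (2) it is that of $\Tor^R(k,k)$. Let $\gamma$ be the reciprocal of its radius of convergence. The first sequence is eventually zero when $X$ is \emph{rationally elliptic}, and the second when $R$ is a complete intersection. In all other cases $\gamma>1$, by theorems of F\'elix, Halperin, and Thomas (\cite{FHT82}) and of Avramov (\cite{Av84}); the space $X$ is then called \emph{rationally hyperbolic}.

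For a free Lie algebra on finitely many generators of degree one, Witt's formula gives $\eps_n\sim\gamma^n/n$. This leads to a basic question. For spaces one has to add up several consecutive ranks, since individual ones may vanish.

\begin{question}\label{Q}
When $\gamma>1$, is the order of growth of $\eps_n$ always $\gamma^n/n$?
\end{question}

Lambrechts obtained estimates of this order for spaces, under an analytic hypothesis on the singularities of the Poincar\'e series (\cite{La}). Such information is hard to come by in general, because the series need not be rational (\cite{An}). For an arbitrary hyperbolic complex of dimension $N$, F\'elix, Halperin, and Thomas proved that
\[
\sum_{i=n+2}^{n+N}\rank\pi_i(X)=\gamma^{\,n+o(n)}
\]
(\cite{FHT09}). They later gave explicit upper and lower bounds, which still leave a subexponential gap (\cite{FHT13}).

For local rings, Avramov showed that the deviations grow exponentially along a subsequence (\cite{Av84}), and Halperin showed that none of them vanishes (\cite{Ha}). Precise asymptotics are known for Golod rings and for certain quadratic monomial algebras (\cite{BDGMS}). There has been much recent progress on the Betti numbers of modules. Kimura bounded the ratios of consecutive Betti numbers (\cite{Ki}), and Lyle proved that a module of infinite projective dimension and curvature $\lambda$ satisfies $\beta_n\gs a\lambda^n$ for some $a>0$ (\cite{Ly}). These results do not answer Question \ref{Q}: deviations are not the Betti numbers of a module, and recovering them from \eqref{product} involves cancellation.

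We answer Question \ref{Q} affirmatively in both settings. Our first theorem is proved as Theorem \ref{spaces}.

\begin{thma}
Let $X$ be a simply connected, rationally hyperbolic, finite CW complex of dimension $N$. There are constants $0<c<C$ such that for every $n\gg0$,
\[
c\,\frac{\gamma^n}{n}\ \ls\ \sum_{i=n+2}^{n+N}\rank\pi_i(X)\ \ls\ C\,\frac{\gamma^n}{n}.
\]
\end{thma}

The number of summands cannot be reduced, and the two bounds cannot be replaced by an asymptotic equivalence; see Examples \ref{exWindow} and \ref{exLimit}. For rings no summation is needed; see Theorem \ref{rings}. Here $\gamma$ is the \emph{curvature} $\curv_R k$ of the residue field.

\begin{thmb}
Let $(R,\m,k)$ be a local ring that is not a complete intersection, and set $\gamma=\curv_Rk$. There are constants $0<c<C$ such that for every $n\gg0$,
\[
c\,\frac{\gamma^n}{n}\ \ls\ \eps_n(R)\ \ls\ C\,\frac{\gamma^n}{n}.
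\]
\end{thmb}

Our starting point is an idea of Lyle and Monta\~no (\cite[Lemma 4.1]{LM}): the numbers of generators of Tor-independent syzygies multiply under tensor product, while the size of that product is constrained, and so Tor-independence restricts the growth of Betti numbers. A related bound on the number of Tor-independent modules is due to Gerko (\cite{Ge}). In \cite{Ly}, Lyle averages over syzygies and shows that such products cannot be iterated indefinitely. We use his averaging and his counting argument to produce a \emph{maximal} tensor product $T$ of syzygies of $k$ that are Tor-independent on average, say with $d$ factors. This determines the partial sums of $\eps_n\gamma^{-n}$ up to a bounded error, but it does not control individual terms.

The new step is to use $T$ as one uses the parameters $x_1^n,\dots,x_d^n$ of a polynomial ring. A generator of $T$ of degree larger than $dn$ has a factor of degree at least $n$. From this we deduce that a local average of $\eps_j\gamma^{-j}$ around $j=m$ is bounded by a constant times the same average around $j=m-n$, for every $n$ up to a fixed fraction of $m$. The constant is independent of $m$ and $n$, and this rules out both isolated peaks and isolated dips.

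Section \ref{prelim} introduces a class of DG algebras that covers spaces and rings at once, and collects what we need about their Lie algebras. In Section \ref{indep} we construct the maximal independent family. Section \ref{main} contains the comparison between degrees $m$ and $m-n$ and the resulting bounds. In Section \ref{apps} we deduce Theorems A and B and give examples.

\section{Notation and preliminary results}\label{prelim}

Degrees are written as subscripts, also for cochain complexes. The letter $\delta$ denotes the degree of the differential. For a graded vector space $V$, we write $\Lambda V$ for the tensor product of the exterior algebra on its odd part and the symmetric algebra on its even part.

\begin{setup}\label{setup}
Throughout, $A=(\Lambda V,\partial)$ is one of the following DG algebras over a field $k$, and $L$ is the indicated graded Lie algebra.
\begin{enumerate}
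\item[(T)] The space $X$ is as in Theorem A, $k=\QQ$, $\delta=1$, and $A$ is the minimal Sullivan model of $X$. Here $V_1=0$ and $L=\pi_*(\Omega X)\otimes\QQ$. See \cite{FHT01}.
\item[(R)] The ring $R$ is as in Theorem B and $\delta=-1$. Completion changes neither $\gamma$ nor the deviations, so we assume $R=Q/I$ with $(Q,\mathfrak n)$ regular and $I\subseteq\mathfrak n^2$. Let $\wt A\to R$ be a minimal model of $R$ over $Q$, and set $A=k\otimes_Q\wt A$. This algebra is quasi-isomorphic to the Koszul complex on a minimal generating set of $\m$. Here $L=\pi^{\gs2}(R)$, with $L_j=\pi^j(R)$. See \cite[\S7.2, \S10.2]{Av98}.
\end{enumerate}
In both cases $V$ is positively graded and of finite type, $\partial V\subseteq\Lambda^{\gs2}V$, and $H_i(A)=0$ for $i>N$. In case (T) the integer $N$ is $\dim X$, and in case (R) we take $N=\edim R$. We set
\[
A^+=\Lambda^{\gs1}V,\qquad v_j=\dim V_j,\qquad \eps_j=\dim L_j.
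\]
In case (R) this notation omits the first deviation, which plays no role.
\end{setup}

We use the following known facts. Graded Lie algebras are understood as in \cite[\S10.1]{Av98}; in particular they carry a squaring operation on odd elements, and the Poincar\'e--Birkhoff--Witt theorem (PBW) holds in every characteristic.

\begin{enumerate}
\item[(F1)] The space $L_j$ is dual to $V_{j+\delta}$. Up to signs, the bracket is dual to the polarization $V\to V\otimes V$ of the quadratic part of $\partial$ (\cite[\S21]{FHT01}, \cite{Av84}).
\item[(F2)] The series $P(t)=\sum_i b_it^i$, where $b_i=\dim\Tor^A_i(k,k)$, equals the product \eqref{product} formed with $\eps_j=\dim L_j$. In case (T) it is the Poincar\'e series of $\Omega X$, and in case (R) it is $P^R_k(t)/(1+t)^{\edim R}$ (\cite{FHT01}, \cite[\S7.1]{Av98}).
\item[(F3)] The radius of convergence $r=1/\gamma$ of $P(t)$ satisfies $0<r<1$ (\cite{FHT82}, \cite{Av84}).
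\item[(F4)] The enveloping algebra $UL$ has finite depth, that is, $\Ext_{UL}(k,UL)\neq0$ (\cite[Theorems A and B]{FHJLT}).
\end{enumerate}
In case (R), the last fact is proved in \cite{FHJLT} for $U\pi^*(R)=\Ext_R(k,k)$. It passes to the ideal $L$ by the Hochschild--Serre spectral sequence, because $U\pi^*(R)$ is finite free over $UL$.

\subsection{Minimal modules}
A DG $A$-module $E$ is \emph{minimal} if it is free as a graded module, $\overline E=k\otimes_AE$ is bounded below and of finite type, and $\partial E\subseteq A^+E$. We write
\[
b_i(E)=\dim\overline E_i\qquad\text{and}\qquad h_i(E)=\dim H_i(E).
\]
Unadorned tensor products of modules are over $A$. They preserve minimality.

Let $E^{<a}$ be the submodule generated by the elements of degree less than $a$, and set $E^{\gs a}=E/E^{<a}$. The differential of a generator of degree $j$ involves only generators of smaller degree; in case (T) this uses $V_1=0$. Hence $E^{<a}$ and $E^{\gs a}$ are minimal DG modules, and $E$ is semifree. The sequence
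\[
0\to E^{<a}\to E\to E^{\gs a}\to0
\]
stays exact after tensoring with any DG module. Its connecting maps have degree $\delta$.

We fix a minimal resolution $G\to k$. Thus $b_i(G)=b_i$, and $H(E\otimes G)\cong\overline E$ naturally in the minimal module $E$.

\begin{lemma}\label{filter}
For minimal modules $E$ and $E'$ we have
\[
h_i(E\otimes E')\ls\sum_u b_u(E)\,h_{i-u}(E').
\]
\end{lemma}

\begin{proof}
Filter $E\otimes E'$ by the submodules $E^{<a}\otimes E'$. The successive quotients are $\overline E_u\otimes_kE'$, and $E^{\gs a}\otimes E'$ is zero in degree $i$ for $a\gg0$.
\end{proof}

For rings, the next lemma also follows from \cite[Theorem B]{Ly}.

\begin{lemma}\label{diverge}
We have $P(t)\to\infty$ as $t$ increases to $r$.
\end{lemma}

\begin{proof}
Let $n\gs1$. By Lemma \ref{filter}, the homology of $G^{<n}$ vanishes in degrees at least $n+N$. Hence the homology of $G^{\gs n}$ lies in degrees $n,\dots,n+N$. Set $\eta_n(t)=\sum_ih_i(G^{\gs n})t^i$. Lemma \ref{filter} gives, for $t>0$,
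\[
\eta_n(t)\ls\Big(\sum_ih_i(A)t^i\Big)\sum_{u=n}^{n+N}b_ut^u .
\]
Applied to $G\otimes G^{\gs n}$, it also gives the coefficientwise inequality
\[
P(t)\preccurlyeq\sum_{i<n}b_it^i+\eta_n(t)P(t).
\]
If $P(r)$ were finite, we could choose $n$ with $\eta_n(r)<1$, and then $t>r$ with $\eta_n(t)<1$. The partial sums of $P(t)$ would be bounded by $(1-\eta_n(t))^{-1}\sum_{i<n}b_it^i$, contrary to the definition of $r$.
\end{proof}

\subsection{Centralizers}
The following consequence of finite depth goes back to the work of F\'elix, Halperin, and Thomas (cf.\ \cite{FHT09}). We include a proof that is valid in every characteristic.

\begin{lemma}\label{central}
There is an integer $s\gs1$ such that the centralizer of $L_{\ls s}$ in $L$ is finite dimensional. In particular, the center of $L$ is finite dimensional.
\end{lemma}

\begin{proof}
Write $(-)^\vee$ for the graded dual and set $D=(UL)^\vee$. By PBW, the restriction of $D$ to a Lie subalgebra $L'$ is a direct sum of shifts of $(UL')^\vee$. We also note that
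\begin{equation}\label{nosocle}
k\otimes_{UL'}(UL')^\vee=0\quad\text{if $L'$ is infinite dimensional.}
\end{equation}
Otherwise some nonzero element of $UL'$ is annihilated by $L'$. So is its leading form in the associated graded algebra $\Lambda L'$, which is impossible.

By (F4) and duality, $\Tor_p^{UL}(k,D)\neq0$ for some $p$. Since Tor commutes with directed unions of algebras, there is an $s$ such that the subalgebra $H$ generated by $L_{\ls s}$ induces a nonzero map
\[
\tau\colon\Tor_p^{UH}(k,D)\to\Tor_p^{UL}(k,D).
\]
Let $Z$ be the centralizer of $L_{\ls s}$, which is also that of $H$.

We first show that the center $Z\cap H$ of $H$ is finite dimensional. By the Hochschild--Serre spectral sequence, no ideal $J$ of $H$ satisfies $\Tor_j^{UJ}(k,D)=0$ for all $j\ls p$. If $Z\cap H$ contained $p+1$ independent even elements, they would span such an ideal, since $UJ$ would be a polynomial ring in $p+1$ variables. Thus the even part of $Z\cap H$ is finite dimensional. The elements of $Z\cap H$ above a sufficiently large degree then form an ideal $J$ for which $UJ$ is an exterior algebra. The module $D$ is free over the exterior algebra on each finite dimensional graded subspace of $J$, so $\Tor_j^{UJ}(k,D)=0$ for $j>0$. Hence $\Tor_0^{UJ}(k,D)\neq0$, and $J$ is finite dimensional by \eqref{nosocle}.

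Consequently, for large $e$ the subalgebra $Z'=Z_{>e}$ meets $H$ in zero. The map $\tau$ factors through $\Tor_p^{UH\otimes_kUZ'}(k,D)$. By the K\"unneth formula, the map from $\Tor_p^{UH}(k,D)$ to this group is a direct sum of maps induced by the projection
\[
(UZ')^\vee\to k\otimes_{UZ'}(UZ')^\vee.
\]
As $\tau\neq0$, \eqref{nosocle} shows that $Z'$ is finite dimensional. So is $Z$.
\end{proof}

\subsection{The module of differentials}
Let $F=A\otimes_kdV$ be the module of K\"ahler differentials of $A$ over $k$, with $\partial(dv)=d(\partial v)$. It is minimal, and $\overline F=V$. Its relation to the bracket of $L$ is used by Briggs in \cite{Br}. We need two simple instances of that relation. The second is a form of the classical fact that Gottlieb elements are central.

\begin{lemma}\label{diff}
Let $s$ be as in Lemma \ref{central}. Set $W=V_{\ls s+1}$ and $F'=G\otimes_kW$.
\begin{enumerate}
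\item[$(1)$] There are a morphism $\varphi\colon F\to F'$ and a constant $C$ such that, if $\rho_j$ denotes the rank of $\overline\varphi$ in degree $j$, then
\[
v_j\ls C(\rho_{j+1}+\dots+\rho_{j+s})\quad\text{for }j\gg0.
\]
\item[$(2)$] For $j\gg0$, every cycle of degree $-j$ in $\Hom_A(F,A)$ induces the zero map $V_j\to k$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a minimal module $E$, the differential induces a map $\partial_1\colon\overline E\to V\otimes_k\overline E$ from $E/A^+E$ to $A^+E/(A^+)^2E$. This map is natural in $E$. For $E=F$ it is the polarization of the quadratic part of $\partial$, so it is dual to the bracket by (F1).

We begin with (1). Let $A$ act on $W$ through $k$. The projection $F\to V\to W$ is a morphism of DG modules, and we lift it through the surjective quasi-isomorphism $F'\to W$ to obtain $\varphi$. By naturality,
\[
\partial_1(\ker\overline\varphi)\subseteq V\otimes_k\ker\overline\varphi.
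\]
Therefore the annihilator $\mathfrak a\subseteq L$ of $\ker\overline\varphi$ satisfies $[L,\mathfrak a]\subseteq\mathfrak a$. It cont$\text{ains}$ $L_{\ls s}$, because $\overline\varphi$ followed by the augmentation is the projection $V\to W$. Moreover, $\dim\mathfrak a_j=\rho_{j+\delta}$. Let $y_1,\dots,y_q$ be a homogeneous basis of $L_{\ls s}$. By Lemma \ref{central}, the map
\[
L_j\to\bigoplus_i\mathfrak a_{j+|y_i|},\qquad x\mapsto([x,y_i])_i,
\]
is injective for $j\gg0$. This proves (1).

For (2), let $y\colon V_j\to k$ be induced by a cycle. Since $\partial_1=0$ for the module $A$, naturality gives $(1\otimes y)\partial_1=0$. Thus $y$ is a central element of $L$, and it vanishes for $j\gg0$ by Lemma \ref{central}.
\end{proof}

\section{Syzygies that are independent on average}\label{indep}

For $p\gs0$, let $Y_p$ be the module $G^{\gs p}$, shifted so that $b_i(Y_p)=b_{p+i}$ for $i\gs0$. This is the $p$th syzygy of $k$. For a tuple $\mathbf p=(p_1,\dots,p_j)$ we set
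\[
T_{\mathbf p}=Y_{p_1}\otimes\dots\otimes Y_{p_j}.
\]
The empty tuple gives $A$. The averages in this section, and the proof of Lemma \ref{bounded}, are adapted from \cite[Section 3]{Ly}.

Choose a sequence $t_\nu$ increasing to $r$ and a nonprincipal ultrafilter $\omega$. For a function $\psi(p)$ such that $|\psi(p)|\ls C(b_p+\dots+b_{p+e})$ for some $C$ and $e$, define
\[
\EE\psi=\lim_\omega\ \frac{1}{P(t_\nu)}\sum_{p\gs0}\psi(p)\,t_\nu^{\,p}.
\]
We call $\EE$ a \emph{mean}. It is linear and positive, and it sends the function $p\mapsto b_p$ to $1$. By Lemma \ref{diverge}, finitely many terms do not affect it. Hence
\begin{equation}\label{shift}
\EE\,\psi(p+n)=\gamma^n\,\EE\,\psi(p)\quad\text{for }n\gs0.
\end{equation}

Given means $\EE_1,\dots,\EE_j$, we average a function of $\mathbf p$ by applying $\EE_1$ to the variable $p_1$, then $\EE_2$ to $p_2$, and so on. We denote the result again by $\EE$. It is defined for every function bounded by a constant multiple of $\prod_a(b_{p_a}+\dots+b_{p_a+e})$, and \eqref{shift} holds in each variable. By Lemma \ref{filter}, we may therefore define, for every minimal module $E$,
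\[
f_i(E)=\EE\,h_i(E\otimes T_{\mathbf p}).
\]
The inequalities among the numbers $h_i$ that come from a long exact sequence remain true for the numbers $f_i$. We also have $f_i(A)=0$ for $i<0$. From \eqref{shift} and Lemma \ref{filter} we obtain
\begin{gather}
f_i(G)=\EE\,b_i(T_{\mathbf p})=\binom{i+j-1}{i}\gamma^i,
\quad\text{that is,}\quad\sum_if_i(G)t^i=(1-\gamma t)^{-j},\label{fG}\\
f_i(E)\ls\sum_ub_u(E)\,f_{i-u}(A).\label{fE}
\end{gather}

\begin{definition}
The sequence $\EE_1,\dots,\EE_j$ is \emph{independent} if $f_i(A)=0$ for $i>N$.
\end{definition}

In other words, on average $T_{\mathbf p}$ has no homology beyond the range in which $A$ does. The empty sequence is independent. The following is the main result of this section.

\begin{thm}\label{maximal}
There are an integer $d\gs1$, an independent sequence of $d$ means, and constants $0<c<C$ such that
\[
c\,(1-\gamma t)^{-d}\ls P(t)\ls C\,(1-\gamma t)^{-d}\quad\text{for }0\ls t<r.
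\]
\end{thm}

We first show that independent sequences cannot be too long.

\begin{lemma}\label{bounded}
The lengths of the independent sequences are bounded.
\end{lemma}

\begin{proof}
Consider an independent sequence of length $j\gs1$. Lemma \ref{filter} gives $f_i(A)\ls\sum_uf_u(G)h_{i-u}(A)$. By \eqref{fG}, we then have $f_i(A)\ls Cj^N$ for $0\ls i\ls N$, with $C$ depending only on $A$. Now \eqref{fE} yields
\[
\binom{N+j}{N+1}\gamma^{N+1}=f_{N+1}(G)\ls\sum_{i=0}^Nb_{N+1-i}\,f_i(A)\ls Cj^N\sum_{i=1}^{N+1}b_i .
\]
The left side is a polynomial in $j$ of degree $N+1$, so $j$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maximal}]
Choose an independent sequence of maximal length $d$. By \eqref{fG} and \eqref{fE},
\[
(1-\gamma t)^{-d}\ls P(t)\sum_{i=0}^Nf_i(A)t^i,
\]
which gives the lower bound.

Suppose that the upper bound fails. Then $(1-\gamma t_\nu)^{-d}/P(t_\nu)\to0$ for some sequence $t_\nu$ increasing to $r$. Let $\EE_{d+1}$ be a mean defined by this sequence, and fix $i>N$. For $u<p$ we have $p+i+\delta-u\gs i>N$, so $f_{p+i+\delta}(G^{<p})=0$ by \eqref{fE}. Thus
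\[
f_i(Y_p)=f_{p+i}(G^{\gs p})\ls f_{p+i}(G)+f_{p+i+\delta}(G^{<p})=f_{p+i}(G).
\]
It follows that $\sum_pf_i(Y_p)t^p\ls t^{-i}(1-\gamma t)^{-d}$, and hence $\EE_{d+1}f_i(Y_p)=0$. This says that $\EE_1,\dots,\EE_{d+1}$ is independent, contradicting the maximality of $d$.

Finally, $d\gs1$ by Lemma \ref{diverge}.
\end{proof}

\begin{cor}\label{mertens}
For real $x\gs1$ we have
\[
\sum_{j\ls x}\eps_j\gamma^{-j}=d\log x+O(1).
\]
\end{cor}

\begin{proof}
For $0\ls t<r$, both $\log(1+t^j)$ and $-\log(1-t^j)$ differ from $t^j$ by at most $r^{2j}/(1-r)$. Also, $\sum_j\eps_jr^{2j}\ls P(r^2)<\infty$. Thus (F2) and Theorem \ref{maximal}, applied with $t=re^{-1/x}$, give
\begin{equation}\label{abel}
\sum_j\eps_jr^je^{-j/x}=d\log x+O(1).
\end{equation}
Subtract this from the same formula for $2x$. The factor $e^{-j/2x}-e^{-j/x}$ is positive for all $j$, and it is bounded away from zero for $x\ls j\ls2x$. Hence $\sum_{x\ls j\ls2x}\eps_jr^j=O(1)$. Summing over dyadic intervals, we get
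\[
\sum_{j\ls x}\eps_jr^j(1-e^{-j/x})=O(1)\qquad\text{and}\qquad\sum_{j>x}\eps_jr^je^{-j/x}=O(1).
\]
The conclusion now follows from \eqref{abel}.
\end{proof}

\section{Main results}\label{main}

We keep the integer $d$, the mean $\EE$, and the functions $f_i$ of Theorem \ref{maximal}, together with $s$, $\varphi$, and $\rho_j$ from Lemma \ref{diff}. A tilde denotes normalization by the growth rate:
\[
\wt v_j=v_jr^j,\qquad\wt b_j=b_jr^j,\qquad\wt\rho_j=\rho_jr^j.
\]
These numbers are zero for $j<0$. Since $v_j=\eps_{j-\delta}$, Corollary \ref{mertens} provides a constant $C$ and an integer $K>1$ such that, for all $x\gs1$,
\begin{equation}\label{blocks}
\sum_{x\ls j\ls8x}\wt v_j\ls C\qquad\text{and}\qquad\sum_{x<j\ls Kx}\wt v_j\gs1.
\end{equation}
In particular, the sequence $(\wt v_j)$ is bounded. Our goal is to localize these estimates.

\begin{thm}\label{DG}
There are constants $c,C>0$ and an integer $l\gs0$ such that for $m\gg0$,
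\[
\wt v_m\ls\frac Cm\qquad\text{and}\qquad\sum_{|j-m|\ls l}\wt v_j\gs\frac cm .
\]
\end{thm}

The next lemma is the central step. In it we use the notation
\[
\sigma_a=\wt v_a+\dots+\wt v_{a+N}\qquad\text{and}\qquad B_l=\wt b_l+\dots+\wt b_{l+N}.
\]

\begin{lemma}\label{key}
There is a constant $C$ such that for all integers $l\gs0$, $n\gs1$, and $a\gs dn+s+1$,
\[
\sum_{j=0}^l\binom{l-j+d-1}{d-1}\wt\rho_{a+j}\ \ls\ C\Big(\sigma_aB_l+\sum_{j=0}^{l-1}\wt b_j\,\sigma_{a-n+l-j}\Big).
\]
\end{lemma}

\begin{proof}
Set $m=a+l+N$ and $Z=G^{<l}$. Fix $\mathbf p=(p_1,\dots,p_d)$ and write $T=T_{\mathbf p}$. The morphism $\varphi$ preserves the submodules $(-)^{<a}$, so there is a commutative square
\[
\begin{array}{ccc}
H_m(F\otimes T\otimes Z)&\xrightarrow{\ \alpha\ }&H_m(F^{\gs a}\otimes T\otimes G)\\[3pt]
{\scriptstyle\beta}\big\downarrow&&\big\downarrow{\scriptstyle\chi}\\[3pt]
H_m(F'\otimes T\otimes Z)&\longrightarrow&H_m((F')^{\gs a}\otimes T\otimes G),
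\end{array}
\]
whose vertical maps are induced by $\varphi$. It shows that
\begin{equation}\label{ranks}
\rank\chi\ls\rank\beta+\dim\coker\alpha .
\end{equation}
We examine the three terms in turn.

The map $\chi$ is the degree $m$ part of $\overline\varphi\otimes1$ on $V_{\gs a}\otimes_k\overline T$. Hence
\[
\rank\chi=\sum_{j=a}^m\rho_j\,b_{m-j}(T).
\]

The map $\alpha$ factors through $H_m(F^{\gs a}\otimes T\otimes Z)$. The two long exact sequences involved give
\[
\dim\coker\alpha\ls h_{m+\delta}(F^{<a}\otimes T\otimes Z)+h_m(F^{\gs a}\otimes T\otimes G^{\gs l}).
\]

To bound $\rank\beta$, let $T^{(i)}$ be the quotient of $T$ obtained by replacing its $i$th factor $Y_{p_i}$ by $(Y_{p_i})^{\gs n}$. We claim that the map
\begin{equation}\label{inj}
H_m(F'\otimes T\otimes Z)\to\bigoplus_{i=1}^dH_m(F'\otimes T^{(i)}\otimes Z)
\end{equation}
is injective. Indeed, since $F'=G\otimes_kW$, this map is the degree $m$ part of
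\[
W\otimes_k\overline T\otimes_k\overline Z\to\bigoplus_{i=1}^dW\otimes_k\overline{T^{(i)}}\otimes_k\overline Z.
\]
The kernel of $\overline T\to\bigoplus_i\overline{T^{(i)}}$ is spanned by tensors all of whose factors have degree less than $n$. So the kernel of the displayed map lies in degrees at most $(s+1)+d(n-1)+(l-1)$. This number is less than $m$, and the claim follows. The composite of $\beta$ with \eqref{inj} factors through $\bigoplus_iH_m(F\otimes T^{(i)}\otimes Z)$. Therefore
\[
\rank\beta\ls\sum_{i=1}^dh_m(F\otimes T^{(i)}\otimes Z).
\]

We now substitute these three estimates in \eqref{ranks} and average over $\mathbf p$. The module $(Y_{p_i})^{\gs n}$ is $Y_{p_i+n}$ with all degrees raised by $n$. Thus \eqref{shift} and \eqref{fG} give
\begin{multline}\label{averaged}
\sum_{j=a}^m\binom{m-j+d-1}{d-1}\rho_j\gamma^{m-j}\\
\ls d\,\gamma^nf_{m-n}(F\otimes Z)+f_{m+\delta}(F^{<a}\otimes Z)+f_m(F^{\gs a}\otimes G^{\gs l}).
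\end{multline}
By independence and \eqref{fE}, every minimal module $E$ satisfies
\[
f_i(E)\ls C_0\sum_{u=i-N}^ib_u(E),\qquad\text{where }C_0=\max_if_i(A).
\]
The module $F^{<a}\otimes Z$ is generated in degrees at most $a+l-2$, and $m+\delta-N\gs a+l-1$. Hence the middle term on the right of \eqref{averaged} is zero. For the other two terms we get
\begin{align*}
r^m\gamma^nf_{m-n}(F\otimes Z)&\ls C_0\,r^{m-n}\sum_{j<l}b_j\sum_{i=0}^Nv_{a-n+l-j+i}
\ls C_0\sum_{j<l}\wt b_j\,\sigma_{a-n+l-j},\\
r^mf_m(F^{\gs a}\otimes G^{\gs l})&\ls C_0\,r^m\sum_{i=0}^Nv_{a+i}\sum_{i=0}^Nb_{l+i}
\ls C_0\gamma^N\sigma_aB_l .
\end{align*}
Multiply \eqref{averaged} by $r^m$. Its left side becomes $\sum_{j=0}^{l+N}\binom{l+N-j+d-1}{d-1}\wt\rho_{a+j}$, which is at least the left side of the asserted inequality.
\end{proof}

For $0<\theta<1$, define the one-sided and two-sided averages
\[
\Phi_\theta(a)=\sum_{j\gs0}\theta^j\,\wt v_{a+j}\qquad\text{and}\qquad\Psi_\theta(m)=\sum_j\theta^{|j-m|}\,\wt v_j .
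\]
Lemma \ref{key} leads to the comparison described in the introduction.

\begin{prop}\label{compare}
There are $\theta\in(0,1)$ and a constant $C$ such that for all $m\gg0$ and all $1\ls n\ls m/4d$,
\[
\Psi_\theta(m)\ls C\,\Psi_\theta(m-n)+C\theta^{m/2}.
\]
\end{prop}

\begin{proof}
Let $1/2\ls\theta<1$, so that $\theta^{-1}\ls2$. Multiply the inequality of Lemma \ref{key} by $\theta^l$ and sum over $l\gs0$. The left side becomes
\[
(1-\theta)^{-d}\sum_{j\gs0}\theta^j\wt\rho_{a+j},
\]
and the right side is at most
\[
C(N+1)2^N\,P(\theta r)\big(\sigma_a+\Phi_\theta(a-n)\big).
\]
By Theorem \ref{maximal}, the product $(1-\theta)^dP(\theta r)$ is bounded independently of $\theta$. By Lemma \ref{diff} (1), for $a\gg0$ the sum $\Phi_\theta(a)$ is at most a constant multiple of $\sum_j\theta^j\wt\rho_{a+j}$, again independently of $\theta$. We conclude that there are constants $C_1$ and $a_0$, \emph{not depending on $\theta$}, such that
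\begin{equation}\label{onesided}
\Phi_\theta(a)\ls C_1\big(\sigma_a+\Phi_\theta(a-n)\big)\quad\text{for }n\gs1\text{ and }a\gs dn+a_0 .
\end{equation}

Now let $m\gs4a_0$ and $1\ls n\ls m/4d$. Then \eqref{onesided} applies to $a=m-i$ for $0\ls i\ls m/2$. Interchanging sums, we find
\[
\sum_{i\gs0}\theta^i\Phi_\theta(m-i)=\frac{\Psi_\theta(m)}{1-\theta^2}
\qquad\text{and}\qquad
\sum_{i\gs0}\theta^i\sigma_{m-i}\ls(N+1)2^N\,\Psi_\theta(m).
\]
As $(\wt v_j)$ is bounded, the terms with $i>m/2$ contribute at most $C_\theta\theta^{m/2}$ to the first sum, where $C_\theta$ does not depend on $m$. Multiplying \eqref{onesided} by $\theta^i$ and summing over $0\ls i\ls m/2$, we obtain
\[
\Psi_\theta(m)\ls(1-\theta^2)\,C_1(N+1)2^N\,\Psi_\theta(m)+C_1\Psi_\theta(m-n)+C_\theta\theta^{m/2}.
\]
Choose $\theta$ so close to $1$ that $(1-\theta^2)C_1(N+1)2^N\ls1/2$. The first term on the right can then be absorbed in the left side.
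\end{proof}

\begin{proof}[Proof of Theorem \ref{DG}]
Fix $\theta$ as in Proposition \ref{compare} and write $\Psi=\Psi_\theta$. The constants below do not depend on $m$.

We start with the upper bound. By \eqref{blocks} and the boundedness of $(\wt v_j)$,
\[
\sum_{m/2\ls m'\ls m}\Psi(m')\ls\frac2{1-\theta}\sum_{m/4\ls j\ls2m}\wt v_j+O(m\theta^{m/4})=O(1).
\]
Averaging the inequality of Proposition \ref{compare} over $1\ls n\ls m/4d$ therefore gives $\Psi(m)=O(1/m)$. Since $\wt v_m\ls\Psi(m)$, there is a constant $C$ with $\wt v_j\ls C/j$ for all $j\gs1$.

For the lower bound, \eqref{blocks} provides an integer $m'$ with $m<m'\ls Km$ and
\[
\Psi(m')\gs\wt v_{m'}\gs\frac1{Km}.
\]
For $m\gg0$ we can pass from $m'$ down to $m$ in at most $8dK$ steps, each of length at most $m/4d$. Applying Proposition \ref{compare} at every step, we get $\Psi(m')\ls C'\Psi(m)+C'\theta^{m/2}$ for some constant $C'$. Hence there is a $c>0$ such that $\Psi(m)\gs2c/m$ for $m\gg0$.

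Finally, we separate the indices $j\gs m/2$ from the others and use the upper bound. This gives
\[
\sum_{|j-m|>l}\theta^{|j-m|}\wt v_j\ls\frac{4C\theta^l}{(1-\theta)\,m}+O(\theta^{m/2}).
\]
For a sufficiently large fixed $l$, this is at most $c/m$ when $m\gg0$. The remaining terms of $\Psi(m)$ then add up to at least $c/m$.
\end{proof}

\section{Homotopy groups and deviations}\label{apps}

Theorem \ref{DG} already contains the upper bounds in Theorems A and B. For the lower bounds, it remains to shorten the interval $|j-m|\ls l$. We do this with Lemma \ref{diff} (2).

\begin{thm}\label{spaces}
In case $(\mathrm T)$, there are constants $0<c<C$ such that for $n\gg0$,
\[
c\,\frac{\gamma^n}{n}\ls\sum_{i=n+2}^{n+N}\rank\pi_i(X)\ls C\,\frac{\gamma^n}{n}.
\]
\end{thm}

\begin{proof}
We have $\rank\pi_i(X)=v_i$, so the upper bound follows from Theorem \ref{DG}.

Let $A'$ be the quotient of $A$ by the sum of $A_{>N}$ and a complement to the cycles in $A_N$. The map $A\to A'$ is a quasi-isomorphism, and $A'$ is finite dimensional and concentrated in degrees $0,2,\dots,N$. As $F$ is semifree, $\Hom_A(F,A)\to\Hom_A(F,A')$ is also a quasi-isomorphism.

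A linear form $y\colon V_j\to k=A'_0$ extends by zero on the other $V_i$ to an element of degree $-j$ in $\Hom_A(F,A')$. By minimality of $F$, its differential lies in
\[
\bigoplus_{i=1}^{N-1}\Hom_k(V_{j+i},A'_{i+1}).
\]
For $j\gg0$, Lemma \ref{diff} (2) shows that this differential is nonzero whenever $y$ is. Hence
\begin{equation}\label{forward}
v_j\ls(\dim A')\,(v_{j+1}+\dots+v_{j+N-1})\quad\text{for }j\gg0.
\end{equation}
Let $l$ be as in Theorem \ref{DG}. By descending induction, \eqref{forward} bounds each of $v_{n+1},v_n,\dots,v_{n+1-2l}$ by a constant multiple of $v_{n+2}+\dots+v_{n+N}$. The lower bound now follows from Theorem \ref{DG} with $m=n+1-l$.
\end{proof}

\begin{thm}\label{rings}
In case $(\mathrm R)$, there are constants $0<c<C$ such that for $n\gg0$,
\[
c\,\frac{\gamma^n}{n}\ls\eps_n(R)\ls C\,\frac{\gamma^n}{n}.
\]
\end{thm}

\begin{proof}
We have $\eps_n(R)=v_{n-1}$ for $n\gs2$. It suffices to find a constant $C'$ with
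\begin{equation}\label{next}
v_j\ls C'v_{j+1}\quad\text{for }j\gg0.
\end{equation}
Indeed, \eqref{next} bounds $\sum_{|j-m|\ls l}\wt v_j$ by a constant multiple of $\wt v_{m+l}$, and then Theorem \ref{DG} gives both inequalities.

Let $\wt F$ be the module of K\"ahler differentials of $\wt A$ over $Q$. It is semifree over $\wt A$, and $A\otimes_{\wt A}\wt F=F$. Set $F^R=R\otimes_{\wt A}\wt F$. This is a complex of free $R$-modules with $\rank F^R_j=v_j$, and its differential vanishes modulo $\m$.

Let $K^Q$ be the Koszul complex on a regular system of parameters of $Q$, and set $K^R=R\otimes_QK^Q$. For $e\gg0$, the subcomplex $J\subseteq K^R$ with $J_i=\m^{e-i}K^R_i$ is exact (\cite[4.1.6]{Av98}). We thus have quasi-isomorphisms of DG $\wt A$-modules
\[
A\longleftarrow\wt A\otimes_QK^Q\longrightarrow K^R\longrightarrow K^R/J,
\]
all compatible with the augmentations to $k$. The degree zero part of $K^R/J$ is the subcomplex $M=R/\m^e$. It follows that the map
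\[
H(\Hom_R(F^R,M))\to H(\Hom_R(F^R,k))
\]
factors through the natural map
\[
H(\Hom_A(F,A))\to H(\Hom_A(F,k))=H(\Hom_R(F^R,k)).
\]
By Lemma \ref{diff} (2), it is zero in degree $-j$ for $j\gg0$. Therefore the kernel of
\[
\Hom_R(F^R_j,M)\to\Hom_R(F^R_{j+1},M)
\]
is contained in $\m\Hom_R(F^R_j,M)$, and the image has length at least $v_j$. This proves \eqref{next}, with $C'$ equal to the length of $M$.
\end{proof}

The constants in Theorem \ref{rings} lie on either side of an integer.

\begin{cor}\label{integer}
Let $R$ be a local ring that is not a complete intersection, and set $\gamma=\curv_Rk$. There is an integer $d\gs1$ such that
\[
0<\liminf_{n\to\infty}\frac{n\,\eps_n(R)}{\gamma^n}\ls d\ls\limsup_{n\to\infty}\frac{n\,\eps_n(R)}{\gamma^n}<\infty .
\]
Moreover, there is an integer $q\gs1$ such that $\eps_{n'}(R)>2\eps_n(R)$ whenever $n\gg0$ and $n'\gs n+q$.
\end{cor}

\begin{proof}
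The outer inequalities and the last assertion follow from Theorem \ref{rings}. The inner inequalities follow from Corollary \ref{mertens}.
\end{proof}

\subsection{Examples}
The following examples show in what sense the theorems are optimal. The asymptotics in them come from Witt's formula for free graded Lie algebras.

\begin{example}\label{exWindow}
Let $X=S^N\vee S^N$ with $N\gs3$. Its homotopy Lie algebra is generated in degree $N-1$, so $\pi_i(X)\otimes\QQ=0$ unless $i\equiv1\pmod{N-1}$. Thus the lower bound of Theorem A fails for sums of fewer than $N-1$ consecutive ranks.
\end{example}

\begin{example}\label{exLimit}
Let $X$ be the product of $S^2\vee S^2$ with a wedge of four copies of $S^3$. Then $N=5$ and $P(t)=(1-2t)^{-1}(1-4t^2)^{-1}$, so $\gamma=2$ and $d=2$. The ratio $n\eps_n/2^n$ tends to $1$ along odd $n$ and to $3$ along even $n$. Hence
\[
\frac n{2^n}\sum_{i=n+2}^{n+5}\rank\pi_i(X)
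\]
tends to $70$ along even $n$ and to $50$ along odd $n$. In particular, the quantity bounded in Theorem A need not be asymptotic to a multiple of $\gamma^n/n$.
\end{example}

\begin{example}
Let $X$ be a wedge with $\lfloor2^i/4i^2\rfloor$ spheres of dimension $i+1$ for each $i\gs1$. Its loop space has Poincar\'e series $(1-g(t))^{-1}$, where $g(t)$ has radius of convergence $1/2$ and $g(1/2)<1$. Then $\gamma=2$ and $\sum_n\eps_n2^{-n}<\infty$, so the lower bound fails. Thus finiteness of the complex in Theorem A cannot be weakened to finite type and finite Lusternik--Schnirelmann category.
\end{example}

\begin{example}
Let $R$ be the tensor product over $k$ of $d$ copies of $k[x,y]/(x,y)^2$. Then $P^R_k(t)=(1-2t)^{-d}$ and $\eps_n(R)\sim d\,2^n/n$. So every positive integer occurs in Corollary \ref{integer}.
\end{example}

We do not know whether the oscillation of Example \ref{exLimit} can occur for a ring.

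\begin{question}
Let $R$ be a local ring that is not a complete intersection. Does the sequence $n\,\eps_n(R)/\gamma^n$ converge?
\end{question}

By Corollary \ref{integer}, the limit is a positive integer whenever it exists.

\begin{thebibliography}{FHJLT}

\bibitem[An]{An} D.~Anick, \emph{A counterexample to a conjecture of Serre}, Ann. of Math. (2) \textbf{115} (1982), 1--33.

\bibitem[Av84]{Av84} L.~L.~Avramov, \emph{Local algebra and rational homotopy}, Ast\'erisque \textbf{113--114} (1984), 15--43.

\bibitem[Av98]{Av98} L.~L.~Avramov, \emph{Infinite free resolutions}, Six lectures on commutative algebra, Progr. Math. \textbf{166}, Birkh\"auser, 1998, 1--118.

\bibitem[BDGMS]{BDGMS} A.~Boocher, A.~D'Al\`i, E.~Grifo, J.~Monta\~no, and A.~Sammartano, \emph{Deviations of graded algebras}, Michigan Math. J. \textbf{65} (2016).

\bibitem[Br]{Br} B.~Briggs, \emph{Vasconcelos' conjecture on the conormal module}, Invent. Math. \textbf{227} (2022), 415--428.

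\bibitem[FHJLT]{FHJLT} Y.~F\'elix, S.~Halperin, C.~Jacobsson, C.~L\"ofwall, and J.-C.~Thomas, \emph{The radical of the homotopy Lie algebra}, Amer. J. Math. \textbf{110} (1988), 301--322.

\bibitem[FHT82]{FHT82} Y.~F\'elix, S.~Halperin, and J.-C.~Thomas, \emph{The homotopy Lie algebra for finite complexes}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{56} (1982), 179--202.

\bibitem[FHT01]{FHT01} Y.~F\'elix, S.~Halperin, and J.-C.~Thomas, \emph{Rational homotopy theory}, Graduate Texts in Mathematics \textbf{205}, Springer, 2001.

\bibitem[FHT09]{FHT09} Y.~F\'elix, S.~Halperin, and J.-C.~Thomas, \emph{Exponential growth and an asymptotic formula for the ranks of homotopy groups of a finite 1-connected complex}, Ann. of Math. (2) \textbf{170} (2009), 443--464.

\bibitem[FHT13]{FHT13} Y.~F\'elix, S.~Halperin, and J.-C.~Thomas, \emph{The ranks of the homotopy groups of a finite dimensional complex}, Canad. J. Math. \textbf{65} (2013), 82--119.

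\bibitem[Ge]{Ge} A.~Gerko, \emph{On the structure of the set of semidualizing complexes}, Illinois J. Math. \textbf{48} (2004), 965--976.

\bibitem[Ha]{Ha} S.~Halperin, \emph{The nonvanishing of the deviations of a local ring}, Comment. Math. Helv. \textbf{62} (1987), 646--653.

\bibitem[Ki]{Ki} K.~Kimura, \emph{On some problems concerning the growth of Betti numbers}, preprint (2026), arXiv:2610.29309.

\bibitem[La]{La} P.~Lambrechts, \emph{Analytic properties of Poincar\'e series of spaces}, Topology \textbf{37} (1998), 1363--1370.

\bibitem[Ly]{Ly} J.~Lyle, \emph{Exponential growth of Bass numbers over local rings}, preprint (2026), arXiv:2612.28548.

\bibitem[LM]{LM} J.~Lyle and J.~Monta\~no, \emph{Extremal growth of Betti numbers and trivial vanishing of (co)homology}, Trans. Amer. Math. Soc. \textbf{373} (2020).

\end{thebibliography}

\end{document}
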